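\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
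\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\title[Lifting crepant resolutions]{Crepant resolutions of linearly reductive quotient singularities lift to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite linearly reductive subgroup scheme of $\mathrm{SL}(V)$ over an algebraically closed field of characteristic $p>0$. We prove that every projective crepant resolution of $V/G$ lifts to the Witt vectors, as a crepant resolution of the canonical lift of $V/G$. Thus the McKay correspondence for such resolutions is the reduction modulo $p$ of the classical one. More generally, in every dimension and for every $p$, the projective crepant models of $V/G$ are the reductions of those in characteristic $0$, and each minimal model on either side is joined to a minimal model on the other side by a flat family. We deduce these results from an extension theorem in mixed characteristic, which says that every function lifts with its orders of vanishing along all crepant divisors preserved.
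\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If $G$ is a finite subgroup of $\SL_n(\C)$, the McKay correspondence describes the crepant resolutions of $\C^n/G$ in terms of $G$. Their exceptional divisors are indexed by the junior conjugacy classes \cite{ItoReid}, and their Betti numbers count conjugacy classes by age \cite{Batyrev}. A crepant resolution need not exist when $n\geq 4$. However, $\C^n/G$ always has minimal models by \cite{BCHM}, and its projective crepant resolutions are the minimal models that happen to be smooth.

In characteristic $p$, the natural counterparts of these groups are the finite linearly reductive group schemes, which may be non-reduced. Liedtke \cite{Liedtke} established a McKay correspondence for them in dimension $2$. Recently Satriano and Usatine \cite{SU} did so in all dimensions, by developing motivic integration for Artin stacks in positive characteristic. Their formula for the Betti numbers of a crepant resolution has the same shape as Batyrev's.

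Every finite linearly reductive $G\subset\SL(V)$ has a canonical lift to characteristic $0$ \cite{LMM}, so one is led to ask whether this agreement of numbers comes from an agreement of spaces. Is every crepant resolution of $V/G$ the reduction of a classical one, or can there be crepant resolutions that exist only in characteristic $p$? When there is no crepant resolution, does $V/G$ have minimal models, and how do they compare with those in characteristic $0$? Neither question is formal. Liftability is not a birational invariant \cite{LiedtkeSatriano}, and the minimal model program is not available in high dimension in positive or mixed characteristic.

In this paper we answer both questions for projective models, with no restriction on the dimension or on $p$.

Here is the difficulty in concrete terms. Crepant models are built from the invariant polynomials that vanish to prescribed orders along a finite list of valuations. In the simplest cases these are the invariants with prescribed multiplicities along an arrangement of linear subspaces. Such interpolation problems can acquire extra solutions modulo $p$. We show that for crepant valuations this never happens.

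\subsection{Main results}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $W$ is its ring of Witt vectors, and $\Kbar$ is an algebraic closure of $W[1/p]$.

\begin{notation}\label{notationLift}
Let $V$ be a finite dimensional $k$-vector space, and let $G\subset\SL(V)$ be a finite linearly reductive subgroup scheme. We write $\cG\subset\SL(\cV)$ for its canonical lift to $W$ (see Section~\ref{sectionQuotients}), and $G_0\subset\SL(V_0)$ for the fiber of this lift over $\Kbar$. Thus $G_0$ is an ordinary finite linear group in characteristic $0$.
\end{notation}

\begin{definition}
Let $Y$ be a normal Gorenstein variety. A \emph{crepant model} of $Y$ is a projective birational morphism $X\to Y$ with $X$ normal and $K_{X/Y}=0$. It is a \emph{minimal model} if $X$ is $\Q$-factorial and terminal. A \emph{crepant divisor} of $Y$ is an exceptional prime divisor over $Y$ of discrepancy $0$.
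\end{definition}

Our first main result is the following.

\begin{maintheorem}[Lifting of crepant resolutions]\label{mainResolutions}
Let $G\subset\SL(V)$ be as in Notation~\ref{notationLift}. Every projective crepant resolution $X\to V/G$ is the special fiber of a projective morphism $\cX\to\cV/\cG$ such that $\cX$ is smooth over $W$ and $\cX_{\Kbar}\to V_0/G_0$ is a crepant resolution. Furthermore, for every prime $\ell\neq p$ there is an isomorphism of graded rings
\[
H^*_{\mathrm{\acute{e}t}}(X,\Z_\ell)\cong H^*_{\mathrm{\acute{e}t}}(\cX_{\Kbar},\Z_\ell).
\]
\end{maintheorem}

Hence the Betti numbers computed in \cite{SU} are, for projective $X$, those of a complex crepant resolution, and the same holds for cup products and for torsion prime to $p$. Theorem~\ref{mainResolutions} also transfers to characteristic $p$ every known obstruction to the existence of a projective crepant resolution. For instance, descend $G_0$ to $\overline{\Q}$ and view it as a complex linear group. Then the theorems of Yamagishi \cite[Theorem 1.1]{Yamagishi} and Verbitsky \cite{Verbitsky} give the following.

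\begin{corollary}
If $V/G$ has a projective crepant resolution, then $G_0$ is generated by junior elements. If in addition $G_0$ preserves a symplectic form, then it is generated by symplectic reflections.
\end{corollary}

The next result applies whether or not a crepant resolution exists.

\begin{maintheorem}[Crepant models in mixed characteristic]\label{mainModels}
Let $G\subset\SL(V)$ be as in Notation~\ref{notationLift}. There are finitely many projective $\bG_m$-equivariant morphisms $\cX^{(j)}\to\cV/\cG$, with $\cX^{(j)}$ flat over $W$, that have the following properties.
\begin{enumerate}[label=(\alph*)]
\item Their special fibers are precisely the crepant models of $V/G$, and their geometric generic fibers are precisely the crepant models of $V_0/G_0$.
\item $V/G$ has a minimal model. Every minimal model of $V/G$, and every minimal model of $V_0/G_0$, is a fiber of some $\cX^{(j)}$ whose two geometric fibers are both minimal models.
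\end{enumerate}
\end{maintheorem}

\begin{remark}
We do not prove the converse of Theorem~\ref{mainResolutions}. By Theorem~\ref{mainModels}, a projective crepant resolution of $V_0/G_0$ has a reduction that is $\Q$-factorial and terminal, but we do not know whether this reduction is smooth. We also do not claim that one fiber of $\cX^{(j)}$ determines the other. Finally, unlike \cite{SU}, we do not treat non-projective resolutions.
\end{remark}

\subsection{Extension of functions in mixed characteristic}

Both theorems follow from a statement in which the group plays no role. By a \emph{resolved cone} we mean, roughly, a graded $W$-algebra $\cR$ whose special fiber $R$ is Gorenstein and strongly $F$-regular, together with a simultaneous resolution over $W$; see Definition~\ref{definitionResolvedCone}. The crepant divisors of the two fibers then correspond to each other. Their orders of vanishing define maps $\tilde v\colon\cR\smallsetminus 0\to\N^s$ and $v\colon R\smallsetminus 0\to\N^s$, and for $b\in\N^s$ we set
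\[
\cA_b=\{g\in\cR\mid\tilde v(g)\geq b\},\qquad A_b=\{f\in R\mid v(f)\geq b\}.
\]

\begin{maintheorem}\label{mainExtension}
For every resolved cone, the following hold.
\begin{enumerate}[label=(\alph*)]
\item The reduction map $\cA_b\to A_b$ is surjective for all $b\in\N^s$.
\item The $W$-algebra $\cS=\bigoplus_{b\in\N^s}\cA_b$ is flat and finitely generated, and its special fiber is $S=\bigoplus_{b\in\N^s}A_b$.
\end{enumerate}
\end{maintheorem}

For quotient singularities, $S$ is a multisection ring on any minimal model, and it is closely related to the Cox rings studied in \cite{Yamagishi}. In equal characteristic $0$, the closest result to Theorem~\ref{mainExtension} that we know is the deformation invariance of Cox rings of terminal $\Q$-factorial Fano varieties, due to de Fernex and Hacon \cite{dFH}. Their proof uses the minimal model program. Extension theorems of this kind can fail in mixed characteristic, where plurigenera are not invariant \cite{Brivio}.

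The proof of (a) has three steps. First we use the restriction theorem of Ma and Schwede \cite{MaSchwede} to show that liftable functions are stable under the Cartier operator. Next we run a version of Siu's induction \cite{Siu, Kawamata} entirely on the special fiber, and conclude that liftability of $f$ depends only on $v(f)$. It then remains to show that the lifting condition forces no extra vanishing along the crepant divisors themselves. We do this by a continuity argument in $b$, which uses Diophantine approximation in the manner of \cite{CasciniLazic}.

For (b) we count free summands of Frobenius pushforwards. This is modeled on the use of the $F$-signature to bound torsion in class groups \cite{CarvajalRojas, Martin}. The expectation that $F$-regularity forces finite generation is discussed in \cite{DST}.

\subsection{The special case of surfaces}

When $\dim V=2$, the only crepant resolution is the minimal resolution. Liedtke \cite[Section 4]{Liedtke} lifts it to $W$ by realizing it as a $G$-Hilbert scheme, which gives the lifting statement of Theorem~\ref{mainResolutions} in that case. In higher dimension no modular description of an arbitrary crepant resolution is known, and our argument does not use one.

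\section{Preliminaries}

We write $\N=\Z_{\geq0}$ and $q=p^e$. Inequalities and floors of vectors are taken coordinatewise, and $\Vert\cdot\Vert$ is the supremum norm. If $g$ is an element of a $W$-algebra, then $\bar g$ denotes its reduction modulo $p$.

\subsection{Resolved cones}

\begin{definition}\label{definitionResolvedCone}
A \emph{resolved cone} consists of a finitely generated normal graded domain $\cR=\bigoplus_{d\geq0}\cR_d$ with $\cR_0=W$, and a projective $\bG_m$-equivariant morphism $\pi\colon\cZ\to\cY=\Spec\cR$ from an integral smooth $W$-scheme, subject to the following conditions.
\begin{enumerate}[label=(\roman*)]
\item $R=\cR/p\cR$ is Gorenstein and strongly $F$-regular.
\item There is a closed subset $\Sigma\subset\cY$, of codimension at least $2$ in each fiber, such that $\pi$ is an isomorphism away from $\Sigma$, and $\pi^{-1}(\Sigma)$ is a union of $\bG_m$-stable prime divisors $\cD_1,\dots,\cD_r$ that are smooth over $W$.
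\item Some integral linear combination of the $\cD_j$ is ample.
\end{enumerate}
\end{definition}

We fix a resolved cone from now until the end of Section~\ref{sectionFiniteGeneration}. Let $Y,Z,D_j$ be the special fibers of $\cY,\cZ,\cD_j$, let $n=\dim Y$, and let $\fm\subset R$ be the ideal of the vertex. Every nonempty closed $\bG_m$-stable subset of $\cY$ contains the vertex of $Y$. In particular $\cR$ is Gorenstein.

\begin{lemma}\label{lemmaDivisors}
Both geometric fibers of each $\cD_j$ are nonempty and irreducible. We have $K_{\cZ/\cY}=\sum_j a_j\cD_j$ with $a_j\geq0$. The crepant divisors of $Y$, and those of $\cY_{\Kbar}$, are the fibers of the $\cD_j$ with $a_j=0$.
\end{lemma}

\begin{proof}
The ring $\Gamma(\cD_j,\cO)$ is a graded domain that is finite over $\cR$. So it has no negative degrees, and its degree $0$ part is a domain finite over $W$, hence local. The special fiber of its spectrum is therefore nonempty and connected. By Stein factorization, so is $D_j$. Since $\cD_j$ is smooth over $W$, it follows that $D_j$ is irreducible and that $\cD_j$ has a $W$-point. Thus its generic fiber is geometrically irreducible.

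The formula for $K_{\cZ/\cY}$ restricts to both fibers. The integers $a_j$ are nonnegative because strongly $F$-regular Gorenstein rings are log terminal \cite{HaraWatanabe}. The last claim follows because every exceptional divisor over a smooth variety has positive discrepancy.
\end{proof}

\begin{notation}\label{notationValuations}
Number the divisors so that $a_j=0$ exactly for $j\leq s$. We set $\tilde v=(\ord_{\cD_i})_{i\leq s}$ and $v=(\ord_{D_i})_{i\leq s}$, and we define the homogeneous ideals $\cA_b$ and $A_b$ as in the introduction. Since $v(\bar g)\geq\tilde v(g)$, the image of $\cA_b$ in $R$ is a homogeneous ideal
\[
C_b\subset A_b .
\]
We have $C_bC_{b'}\subset C_{b+b'}$. We also have $\cA_b\cap p\cR=p\cA_b$, so $C_b=\cA_b\otimes_Wk$. For a nonzero ideal $J\subset R$, we let $v(J)$ be the coordinatewise minimum of $v$ on $J$.
\end{notation}

Theorem~\ref{mainExtension} is trivial if $s=0$, so in proving it we assume $s\geq1$. We fix a very ample line bundle $\cL=\cO_\cZ(-\sum_jc_j\cD_j)$, and we set $L=\cL|_Z$ and $c=(c_1,\dots,c_s)$. By normality, the sections of $\cL$ are elements of $\cR$, so $c_j\geq0$. The same reasoning applies to every ample combination of the $\cD_j$, and ampleness is an open condition, so in fact $c_j\geq1$.

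\subsection{The Cartier operator}

Choose a homogeneous generator of $\omega_Y$, and use it to identify rational $n$-forms with rational functions. The Cartier operator becomes an additive map $T\colon k(Y)\to k(Y)$ with $T(f^pg)=fT(g)$. It takes homogeneous elements to homogeneous elements, and $T^e$ generates $\Hom_R(F^e_*R,R)$ as an $F^e_*R$-module. Strong $F$-regularity says that
\begin{equation}\label{eqFregular}
T^e(fR)=R\quad\text{for all nonzero $f\in R$ and all $e\gg0$.}
\end{equation}
In particular $T(R)=R$.

The sheaf $\omega_Z$ is identified with $\omega=\cO_Z(\sum_ja_jD_j)\supset\cO_Z$. Since $Z$ is smooth, and hence strongly $F$-regular, we have equalities of sheaves
\begin{equation}\label{eqOnZ}
T(\omega)=\omega,\qquad T^e(\cO_Z)=\omega\quad\text{for $e\gg0$.}
\end{equation}
For $i\leq s$, the sheaves $\omega$ and $\cO_Z$ agree at the generic point of $D_i$. So $T$ preserves the local ring there, and therefore
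\begin{equation}\label{eqOrders}
T^e(A_{qb})\subset A_b .
\end{equation}

\subsection{Test ideals}

We write $\tau(R,f^\lambda)$ for the test ideal; see \cite{SchwedeTucker}. It commutes with localization and completion, it is unchanged when $\lambda$ is increased by a small enough amount, and $\tau(R,f^{1/q})=T^e(fR)$. We need one result from mixed characteristic commutative algebra.

\begin{theorem}[Ma--Schwede]\label{theoremMaSchwede}
Let $O$ be a complete normal Gorenstein local domain of mixed characteristic $(0,p)$, with perfect residue field and with $O/p$ normal. Let $g\in O\smallsetminus pO$, let $\lambda\in\Z_{(p)}$ be positive, and let $N\to\Spec O$ be a proper birational morphism with $N$ normal. Then every element of $\tau(O/p,\bar g^\lambda)$ is the reduction of an element of
\[
\Gamma\bigl(N,\cO_N(K_{N/O}-\lfloor\lambda\Div_N g\rfloor)\bigr)\subset O.
\]
\end{theorem}

\begin{proof}
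Let $\mathsf B$ be a sufficiently large perfectoid big Cohen--Macaulay $O^+$-algebra. By the restriction theorem \cite[Theorem F]{MaSchwede}, the ideal $\tau(O/p,\bar g^\lambda)$ is contained in the image of $\tau_{\mathsf B}(O,\lambda\Div g+\frac12\Div p)$. By the comparison with multiplier ideals \cite[Theorem B]{MaSchwede}, the latter is contained in the displayed ideal.
\end{proof}

\section{Liftable functions and the Cartier operator}

In this short section we show that the ideals $C_b$ satisfy the analogue of \eqref{eqOrders}.

\begin{proposition}\label{propositionStable}
For all $b\in\N^s$ and $e\geq1$, we have $T^e(C_{qb})\subset C_b$.
\end{proposition}

\begin{proof}
Let $g\in\cA_{qb}$ with $\bar g\neq0$. Choose $\lambda\in\Z_{(p)}$ with $\lambda>1/q$ and $\tau(R,\bar g^\lambda)=\tau(R,\bar g^{1/q})$. This ideal contains $T^e(\bar g)$.

Let $O$ be the completion of $\cR$ at the vertex of $Y$, and let $N=\cZ\times_\cY\Spec O$. The map $\cR\to O$ is regular. Hence $O$ satisfies the hypotheses of Theorem~\ref{theoremMaSchwede}, the scheme $N$ is regular, and the $\cD_j$ pull back to reduced divisors on $N$. For $i\leq s$, the coefficient of $K_{N/O}$ along the pullback of $\cD_i$ is $0$, and that of $\lfloor\lambda\Div_Ng\rfloor$ is at least $\lfloor\lambda qb_i\rfloor\geq b_i$. By flat base change, the elements of $O$ that vanish to these orders form the ideal $\cA_bO$.

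Thus Theorem~\ref{theoremMaSchwede} gives $T^e(\bar g)\in C_b\cdot(O/p)$. A homogeneous ideal of $R$ is contracted from the completion at $\fm$, so $T^e(\bar g)\in C_b$.
\end{proof}

\begin{notation}
For an ideal $J\subset R$, we set
\[
J^\sharp=\sum_{e\geq1}T^e(J^{q}),
\]
and we let $J^{\sharp N}$ be the result of applying this operation $N$ times. The operation preserves inclusions, and $(fJ)^\sharp=fJ^\sharp$ for $f\in R$. Since $C_b^q\subset C_{qb}$, Proposition~\ref{propositionStable} gives
\begin{equation}\label{eqSharp}
C_b^\sharp\subset C_b .
\end{equation}
\end{notation}

\section{Siu's induction on the special fiber}

The goal of this section is to prove that $C_b$ is cut out by the crepant valuations.

\begin{theorem}\label{theoremSaturated}
If $b\in\N^s$ and $f\in R$ satisfies $v(f)\geq v(C_b)$, then $f\in C_b$.
\end{theorem}

We will deduce this from the following proposition. It expresses the fact that iterating $\sharp$ removes every vanishing condition other than the crepant ones.

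\begin{proposition}\label{propositionSiu}
Let $J\subset R$ be an ideal whose zero locus has codimension at least $2$, and let $f\in R$ satisfy $v(f)\geq v(J)$. Then there are a nonzero ideal $U\subset R$ and an integer $N$ such that $fU\subset(UJ)^{\sharp N}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theoremSaturated}]
For large $m$, the ideal $C_b$ contains the reductions of all sections of $\cL^m$, so its zero locus is contained in $\Sigma$. Apply Proposition~\ref{propositionSiu} with $J=C_b$. We claim that $f^jU\subset C_{jb}$ for all $j\geq0$. This is clear for $j=0$. If it holds for $j$, then \eqref{eqSharp} gives
\[
f^{j+1}U\subset f^j(UC_b)^{\sharp N}=(f^jUC_b)^{\sharp N}\subset C_{(j+1)b}^{\sharp N}\subset C_{(j+1)b}.
\]
This proves the claim. For $e\gg0$, it follows from \eqref{eqFregular} and Proposition~\ref{propositionStable} that
\[
f\in fT^e(U)=T^e(f^qU)\subset T^e(C_{qb})\subset C_b.\qedhere
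\]
\end{proof}

We now turn to Proposition~\ref{propositionSiu}. By a \emph{fractional ideal} we mean a nonzero coherent subsheaf $\cI$ of the function field of $Z$ that is contained in $\cO_Z$ away from $\bigcup_jD_j$. Its global sections $\Gamma(\cI)$ form an ideal of $R$. We define another fractional ideal by
\[
\cI'=T(\omega\,\cI^p).
\]
This operation commutes with localization and with multiplication by invertible fractional ideals. By \eqref{eqOnZ} we have $\cI'\supset\omega\cI$ and $\cO_Z'=\omega$.

\begin{lemma}\label{lemmaGlobal}
If $\cI$ is a fractional ideal, then $\Gamma(L^m\cI')\subset\Gamma(L^m\cI)^\sharp$ for all $m\gg0$.
\end{lemma}

\begin{proof}
Fix $e$ with $T^e(\cO_Z)=\omega$. Then $T^e(\cI^{pq})\supset\omega\,\cI^p$, so the image of the $\cO_Z$-linear map $T^{e+1}$ on $F^{e+1}_*\cI^{pq}$ contains $\cI'$. By Serre vanishing for the kernel of this map,
\[
\Gamma(L^m\cI')\subset T^{e+1}\bigl(\Gamma(L^{mpq}\cI^{pq})\bigr)\quad\text{for $m\gg0$.}
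\]
On the product $Z^{pq}$, the sheaf $\cI^{\boxtimes pq}$ surjects onto the pushforward of $\cI^{pq}$ along the diagonal. Serre vanishing for the kernel of this surjection, together with the K\"unneth formula, gives $\Gamma(L^{mpq}\cI^{pq})=\Gamma(L^m\cI)^{pq}$ for $m\gg0$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemmaLocal}
Let $\cI_0\subset\cO_Z$ be an ideal sheaf whose zero locus has codimension at least $2$, and define $\cI_{j+1}=\omega^{-1}\cI_j'$. Then $\cI_j=\cO_Z$ for $j\gg0$.
\end{lemma}

\begin{proof}
The $\cI_j$ form an increasing chain of ideal sheaves, so they stabilize at some $\cI$ with $\cI'=\omega\cI$. Suppose $\cI\neq\cO_Z$. Let $z$ be a generic point of its zero locus, and let $\fn$ be the maximal ideal of $\cO_{Z,z}$. Since $\cI_z$ is $\fn$-primary, there is an element $g\in\cO_{Z,z}\smallsetminus\cI_z$ with $g\fn\subset\cI_z$.

The regular local ring $\cO_{Z,z}$ has dimension at least $2$. If $x_1,x_2$ are part of a regular system of parameters, then $(x_1x_2)^{p-1}$ lies in $\fn^p$ and not in $\fn^{[p]}$. It is therefore part of a basis of the free module $F_*\cO_{Z,z}$, which shows that $\fn'=\omega_z$. Hence $g\omega_z=(g\fn)'\subset\cI_z'=\omega_z\cI_z$, a contradiction.
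\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionSiu}]
Write $J\cO_Z=\cO_Z(-\Phi)\cI_0$, where $\Phi$ is an effective divisor supported on $\bigcup_jD_j$ and the zero locus of $\cI_0$ has codimension at least $2$. Applying the operation $\cI\mapsto\cI'$ to $J\cO_Z$ a total of $N$ times gives $\omega^N(-\Phi)\cI_N$. By Lemma~\ref{lemmaLocal}, this equals $\omega^N(-\Phi)$ for large $N$.

For large $N$ we also have $f\in\Gamma(\omega^N(-\Phi))$. Indeed, along $D_j$ with $j\leq s$ this is the hypothesis on $f$, and along the other $D_j$ it holds because $a_j>0$.

Fix such an $N$, and let $U=\Gamma(L^m)$ with $m\gg0$. Serre vanishing gives $UJ=\Gamma(L^m\cdot J\cO_Z)$. Applying Lemma~\ref{lemmaGlobal} a total of $N$ times, we obtain
\[
(UJ)^{\sharp N}\supset\Gamma(L^m\omega^N(-\Phi))\supset fU.\qedhere
\]
\end{proof}

\section{The extension theorem}

In this section we prove Theorem~\ref{mainExtension}(a). Theorem~\ref{theoremSaturated} shows that $C_b=A_{v(C_b)}$, so what remains is to control $v(C_b)$.

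\begin{definition}
For $i\leq s$, let $\cO_i$ be the local ring of $\cZ$ at the generic point of $D_i$, and let $x_i\in\cO_i$ be an equation for $\cD_i$. An element $g\in\cR$ is \emph{exact of order $b$} if $\tilde v(g)=v(\bar g)=b$. Equivalently, $g/x_i^{b_i}$ is a unit of $\cO_i$ for all $i\leq s$. A vector $b\in\N^s$ is \emph{good} if there is an exact element of order $b$.
\end{definition}

\begin{notation}\label{notationCones}
The good vectors form a submonoid of the monoid $M=v(R\smallsetminus0)$. We let $P\subset Q\subset\R^s$ be the closed convex cones spanned by the good vectors and by $M$, respectively.

Every globally generated combination of the $\cD_j$ gives a good vector. Since ampleness is open, $c$ lies in the interior of $P$, and the good vectors generate the group $\Z^s$. We fix a section $\tilde h$ of $\cL$ that is exact of order $c$, and we let $h\in R$ be its reduction.
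\end{notation}

We begin by showing that lifting holds in a neighborhood of $P$ of fixed width.

\begin{proposition}\label{propositionGap}
There is an $\varepsilon>0$ such that $C_b=A_b$ for every $b\in\N^s$ whose distance to $P$ is less than $\varepsilon$.
\end{proposition}

\begin{proof}
By \eqref{eqFregular} there is a $q_0=p^{e_0}$ with $T^{e_0}(hR)=R$. Then $T^e(h^{q/q_0}R)=R$ for all $e\geq e_0$. We take $\varepsilon=1/(3q_0)$.

Given $b$, choose finitely many good vectors $\gamma_j$ and real numbers $\lambda_j\geq0$ with $\Vert b-\sum_j\lambda_j\gamma_j\Vert<\varepsilon$. The vector
\[
\gamma=\sum_j\lceil q\lambda_j\rceil\gamma_j+\lceil q\varepsilon\rceil c
\]
is good, and for $e\gg0$ it satisfies $qb\leq\gamma\leq qb+3q\varepsilon c$. An exact element of order $\gamma$ lies in $\cA_{qb}$, so
\[
v(C_{qb})\leq\gamma\leq qb+(q/q_0)c .
\]
Now let $f\in A_b$. Theorem~\ref{theoremSaturated} shows that $f^qh^{q/q_0}\in C_{qb}$. By Proposition~\ref{propositionStable},
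\[
f\in fT^e(h^{q/q_0}R)=T^e(f^qh^{q/q_0}R)\subset C_b.\qedhere
\]
\end{proof}

The next proposition is the openness step of the argument.

\begin{proposition}\label{propositionOpen}
If $b\in c+M$ and $C_b=A_b$, then $b$ lies in the interior of $P$.
\end{proposition}

\begin{proof}
Choose $f\in R$ with $v(f)=b-c$, and choose generators $u_0=h,u_1,\dots,u_l$ of $\Gamma(Z,L)$. Since $L$ is very ample, $\Spec R[u_1/h,\dots,u_l/h]$ is an open subset of $Z$, and it contains the generic points of $D_1,\dots,D_s$. Each $fu_j$ lies in $A_b=C_b$, so it lifts to some $g_j\in\cA_b$. The element $g_0$ is exact of order $b$.

Let $B$ be the normalization of $B_0=\cR[g_1/g_0,\dots,g_l/g_0]$. It is contained in $\cR[1/g_0]$ and in each $\cO_i$. The inclusion $B_0\subset\cO_i$ defines a birational morphism to $\Spec B_0$ from a neighborhood in $\cZ$ of the generic point of $D_i$. On the special fiber this morphism is an immersion, so it is quasi-finite at that point. By Zariski's main theorem, $\cO_i=B_{\fp_i}$ for a prime $\fp_i\subset B$.

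Let $\fq$ be a height one prime of $\cR[1/g_0]$ that contains $\tilde h$. We claim that $\fq\cap B\not\subset\fp_i$ for all $i$. Indeed, $\fq$ is not in $\Sigma$, so it defines a point of $\cZ$ outside $\cD_i$. If $\fq\cap B\subset\fp_i$, then $\cO_i\subset\cR[1/g_0]_\fq$, so this point lies in $\Spec\cO_i$. But $\tilde h$ is invertible on $\Spec\cO_i\smallsetminus\cD_i$, a contradiction.

There are finitely many such $\fq$. By prime avoidance, some $\psi\in B$ lies in all of them and in none of the $\fp_i$. For large $a$ we have $\psi^a/\tilde h\in\cR[1/g_0]$ by normality. Hence
\[
g=g_0^m\psi^a/\tilde h
\]
lies in $\cR$ for some $m\geq1$. Since $\psi$ is a unit in every $\cO_i$, the element $g$ is exact of order $mb-c$. Thus $mb\in c+P$, and $c+P$ is contained in the interior of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainExtension}(a)]
It is enough to show that $P=Q$. Indeed, if $f\in A_b$ is nonzero, then $v(f)\in Q=P$, and Proposition~\ref{propositionGap} gives $f\in C_{v(f)}\subset C_b$.

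Suppose $P\neq Q$. The segment from $c$ to a point of $Q\smallsetminus P$ meets the boundary of $P$ at a point $\beta$ in the interior of $Q$. Choose a nonzero linear function $\phi$ on $\R^s$ with $\phi\geq0$ on $P$ and $\phi(\beta)=0$.

Choose finitely many elements of $M$ that generate the group $\Z^s$ and span a cone $Q'$ with $\beta$ in its interior. The monoid they generate contains a translate of $Q'\cap\Z^s$. So there is a $t_0>0$ such that every lattice point within distance $1$ of the ray $\{t\beta\mid t\geq t_0\}$ lies in $c+M$.

Let $\varepsilon<1$ be as in Proposition~\ref{propositionGap}. We claim that some lattice point $b$ within distance $\varepsilon$ of this ray has $\phi(b)\leq0$. The closure $H$ of the image of the ray in $\R^s/\Z^s$ is a closed subsemigroup of a compact group, hence a subgroup. So there are $b'\in\Z^s$ and $t'\geq t_0$ such that $\delta=b'-t'\beta$ has norm less than $\varepsilon$. If $\phi(b')\leq0$, we take $b=b'$. Otherwise $\phi(\delta)>0$. The class of $\delta$ is the class of $-t'\beta$, so it lies in $H$. Hence there are $b\in\Z^s$ and $t\geq t_0$ with $t\beta-b$ as close to $\delta$ as we like. Then $\Vert t\beta-b\Vert<\varepsilon$ and $\phi(b)<0$, which proves the claim.

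For this $b$ we have $b\in c+M$, and $C_b=A_b$ by Proposition~\ref{propositionGap}. So $b$ lies in the interior of $P$ by Proposition~\ref{propositionOpen}. This contradicts $\phi(b)\leq0$.
\end{proof}

\section{Finite generation}\label{sectionFiniteGeneration}

In this section we prove Theorem~\ref{mainExtension}(b). We view $S$ as the subring $\bigoplus_bA_bt^b$ of $R[t_1,\dots,t_s]$. We fix a nonzero homogeneous element $y\in A_{(1,\dots,1)}$.

\begin{lemma}\label{lemmaSignature}
There are $\delta,\eta>0$ with the following property. For all $e\gg0$, there are an integer $\rho\geq\delta q^n$ and elements $u_1,\dots,u_\rho,u'_1,\dots,u'_\rho\in R$ such that the matrix
\[
\bigl(T^e(y^{\lceil\eta q\rceil}u_\alpha u'_{\alpha'})\bigr)_{\alpha,\alpha'}
\]
has determinant in $k^\times$.
\end{lemma}

\begin{proof}
Let $I_e=\{u\in R\mid T^e(uR)\subset\fm\}$, an ideal containing $\fm^{[q]}$. Its colength is the free rank of $F^e_*R_\fm$. Since $R$ is strongly $F$-regular, its $F$-signature is positive \cite{AberbachLeuschke}. That is, there is a $\delta>0$ such that this colength is at least $2\delta q^n$ for $e\gg0$.

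For $a\geq0$, the pairing $(u,u')\mapsto T^e(y^auu')\bmod\fm$ has kernel $(I_e:y^a)$. Its rank is therefore
\[
\dim_kR/I_e-\dim_kR/(I_e,y^a)\;\geq\;2\delta q^n-a\dim_kR/(\fm^{[q]},y).
\]
The last dimension is $O(q^{n-1})$. So if $\eta$ is small and $a=\lceil\eta q\rceil$, the rank $\rho$ is at least $\delta q^n$ for $e\gg0$. Choose homogeneous $u_\alpha,u'_{\alpha'}$ that give a nonzero minor of size $\rho$ modulo $\fm$. The corresponding determinant is homogeneous and not in $\fm$, so it lies in $k^\times$.
\end{proof}

\begin{proposition}\label{propositionIntegral}
Fix integers $N>1/\delta$ and $l>1/\eta$. Let $m\in\N^s$ satisfy $\Vert m\Vert\geq2Nl^s$, and let $S'\subset S$ be the subring generated by the $A_bt^b$ with $b\leq m$ and $b\neq m$. Then every element of $A_mt^m$ is integral over $S'$.
\end{proposition}

\begin{proof}
Suppose that $gt^m$ is not integral over $S'$, where $g\in A_m$. Then there is a valuation $w$ of $k(Y)(t_1,\dots,t_s)$ with $w\geq0$ on $S'$ and $w(gt^m)<0$.

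Take $e\gg0$ and set $d=\lceil q/\Vert m\Vert\rceil$. For $0\leq j<Nl^s$ we have $jd<q$. Divide the unit cube into $l^s$ cubes of side $1/l$. Among the vectors $jdm/q$, some $N$ have their fractional parts in the same small cube. Let $d_1<\dots<d_N$ be the corresponding values of $jd$, and set $\beta_i=\lfloor d_im/q\rfloor$. Then
\begin{equation}\label{eqApproximation}
(d_i-d_{i'})m+\eta q\,(1,\dots,1)\;\geq\;q(\beta_i-\beta_{i'})\qquad\text{for all $i,i'$.}
\end{equation}
For $i>i'$ we have $0\leq\beta_i-\beta_{i'}\leq m$. Looking at a largest coordinate of $m$, we see that $\beta_i-\beta_{i'}$ is neither $0$ nor $m$.

Consider the square matrix of size $N\rho$ whose $(i,i')$ block is
\[
\Bigl(T^e\bigl(y^{\lceil\eta q\rceil}u_\alpha u'_{\alpha'}\,g^{d_i-d_{i'}}\bigr)\,t^{\beta_i-\beta_{i'}}\Bigr)_{\alpha,\alpha'} .
\]
Up to scaling rows and columns, its entries are the values of the bilinear form $(x,x')\mapsto T^e(y^{\lceil\eta q\rceil}xx')$ on the vectors $u_\alpha g^{d_i}$ and $u'_{\alpha'}g^{-d_{i'}}$ of $F^e_*k(Y)$. This vector space has dimension $q^n<N\rho$ over $k(Y)$, so the matrix is singular.

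We now estimate its entries. The diagonal blocks have entries in $R\subset S'$ and determinant in $k^\times$. If $i>i'$, then \eqref{eqApproximation} and \eqref{eqOrders} show that the entries lie in $A_{\beta_i-\beta_{i'}}t^{\beta_i-\beta_{i'}}\subset S'$, so $w\geq0$ on them. If $i<i'$, then multiplying an entry by $gt^m$ gives
\[
T^e\bigl(y^{\lceil\eta q\rceil}u_\alpha u'_{\alpha'}\,g^{q+d_i-d_{i'}}\bigr)\,t^{m+\beta_i-\beta_{i'}},
\]
which lies in $S'$ for the same reason. Since $w(gt^m)<0$, we have $w>0$ on these entries.

Thus the matrix has entries in the valuation ring of $w$, and over the residue field it is block triangular with invertible diagonal blocks. Hence it is invertible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainExtension}(b)]
By Proposition~\ref{propositionIntegral} and induction, $S$ is integral over the subring generated by the $A_bt^b$ with $\Vert b\Vert<2Nl^s$. This subring is a finitely generated $k$-algebra with the same fraction field as $S$. By finiteness of normalization, $S$ is finitely generated.

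The ring $\cS$ is torsion-free, hence flat over $W$. By part (a) and Notation~\ref{notationValuations}, we have $\cS\otimes_Wk=S$. Now $\cS$ is graded by $\N^s\times\N$, using $b$ and the grading of $\cR$, and each graded piece is a finite $W$-module. By Nakayama's lemma, homogeneous lifts of homogeneous generators of $S$ generate $\cS$.
\end{proof}

\section{Quotients by finite linearly reductive group schemes}\label{sectionQuotients}

In this section we apply Theorem~\ref{mainExtension} to $V/G$ and prove Theorem~\ref{mainModels}.

\subsection{The canonical lift}

We recall the construction from \cite[Section 2]{LMM} and \cite[Section 2]{Liedtke}. The group scheme $G$ is the semidirect product of a diagonalizable group scheme and a constant group of order prime to $p$. The same character group, constant group and action define a finite flat linearly reductive group scheme $\cG$ over $W$. Since $G$ has no higher cohomology, each representation of $G$ lifts to $\cG$, uniquely up to isomorphism. In particular $V$ lifts to a faithful representation $\cV$ with trivial determinant.

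We set $\cR=W[\cV]^\cG$ and $\cY=\cV/\cG=\Spec\cR$. Taking invariants commutes with base change, so the geometric fibers of $\cY$ are $Y=V/G$ and $Y_0=V_0/G_0$. Both are $\Q$-factorial, being normal varieties with a finite cover by affine space.

\begin{proposition}\label{propositionResolvedCone}
There is a morphism $\cZ\to\cY$ that makes $\cR$ into a resolved cone.
\end{proposition}

\begin{proof}
The ring $\cR$ is a finitely generated normal graded domain. The ring $R=k[V]^G$ is a direct summand of a polynomial ring, so it is strongly $F$-regular. By \cite[Section 11]{SU}, it is Gorenstein, and $G$ acts freely on $V$ in codimension $1$. The latter also holds for $G_0\subset\SL(V_0)$.

We apply the destackification theorem of Bergh and Rydh \cite[Theorem B]{BerghRydh} to the smooth tame stack $[\cV/\cG]$ over $W$, with the empty divisor. It produces a sequence of blow-ups and root constructions with smooth centers. The coarse space $\cZ$ of the last stack is smooth over $W$, and the total exceptional divisor induces a simple normal crossings divisor on $\cZ$ relative to $W$. The map $\cZ\to\cY$ is projective, with an ample divisor supported on this divisor; see the remark on projectivity in \cite[Section 1]{BerghRydh}.

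The sequence is functorial for smooth stabilizer preserving morphisms. Applying this to the action and projection maps $\bG_m\times[\cV/\cG]\to[\cV/\cG]$ shows that it is $\bG_m$-equivariant. Let $\cU\subset[\cV/\cG]$ be the locus with trivial stabilizers. Applying functoriality to the inclusion of $\cU$ and to $\cU\to\Spec W$ shows that no center meets $\cU$. So the image $\Sigma\subset\cY$ of the centers has codimension at least $2$ in each fiber.
\end{proof}

\subsection{Crepant models}

For $b\in\N^s$, we set
\[
\cX_b=\Proj\bigoplus_{m\geq0}\cA_{mb}.
\]
By Theorem~\ref{mainExtension}, this is flat over $W$ and projective over $\cY$, with special fiber $\Proj\bigoplus_mA_{mb}$. It inherits a $\bG_m$-action from the grading of $\cR$. By flat base change and Lemma~\ref{lemmaDivisors}, the ideal $\cA_b\otimes_W\Kbar$ is cut out by the crepant divisors of $Y_0$ in the same way that $A_b$ is cut out by those of $Y$.

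Let $\Theta\subset\N^s$ be the set of degrees of a finite set of homogeneous generators of $\cS$. The scheme $\cX_b$ is the GIT quotient of $\Spec\cS$ by $\bG_m^s$ for the character $b$. A point is semistable exactly when $b$ lies in the cone spanned by the degrees of the generators that do not vanish there. Hence $\cX_b$ depends only on which of the finitely many cones spanned by subsets of $\Theta$ contain $b$.

\begin{lemma}\label{lemmaModels}
The crepant models of $Y$ are precisely the special fibers of the $\cX_b$, and the crepant models of $Y_0$ are precisely their geometric generic fibers.
\end{lemma}

\begin{proof}
The two cases have the same proof, so we write it for $Y$. Let $X\to Y$ be a crepant model. Its exceptional divisors are among $D_1,\dots,D_s$, viewed as divisors over $Y$. Since $Y$ is $\Q$-factorial, there is a very ample exceptional divisor $-\sum_ib_iD_i$ on $X$. Here $b_i\geq0$, and we put $b_i=0$ if $D_i$ does not appear on $X$. Its section ring is $\bigoplus_mA_{mb}$, so $X$ is the special fiber of $\cX_b$.

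Conversely, let $b\neq0$. By finite generation, there is an $m$ such that $I=A_{mb}$ satisfies $I^j=A_{jmb}$ for all $j$. Then the special fiber of $\cX_b$ is the blow-up of $I$, and it is normal. Its exceptional divisors give the Rees valuations of $I$. These form the unique minimal finite set of valuations that determines the integral closures of all powers of $I$ \cite[Sections 10.1--10.2]{SwansonHuneke}. The valuations $\ord_{D_i}$ with $i\leq s$ determine these integral closures, so all exceptional divisors are crepant.
\end{proof}

Let $M$ and $Q$ be as in Notation~\ref{notationCones}. We call $b\in\N^s$ \emph{generic} if it lies in the interior of $Q$ and in no proper subspace spanned by elements of $\Theta$.

\begin{lemma}\label{lemmaGeneric}
If $b$ is generic, then both geometric fibers of $\cX_b$ are minimal models.
\end{lemma}

\begin{proof}
Let $X$ be either fiber. For all lattice points $b'$ in a small open cone around $b$, we have $\cX_{b'}=\cX_b$. For sufficiently divisible $m$, the ideal $\cA_{mb'}\cO_X$ is thus invertible, and it defines an exceptional Cartier divisor on $X$. We may also assume $mb'\in M$, and then $mb'$ is good by Theorem~\ref{mainExtension}(a). So the vector of orders of this Cartier divisor along the $s$ crepant valuations is $mb'$.

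It follows that the exceptional Cartier divisors on $X$ form a group of rank at least $s$. By Lemma~\ref{lemmaModels}, there are at most $s$ exceptional prime divisors on $X$. So all $s$ crepant divisors appear on $X$, which means that $X$ is terminal. Moreover each of them is $\Q$-Cartier. Since $Y$ and $Y_0$ are $\Q$-factorial, so is $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainModels}]
We take the $\cX^{(j)}$ to be the finitely many distinct $\cX_b$. Part (a) is Lemma~\ref{lemmaModels}. Generic vectors exist because $Q$ has nonempty interior, so $Y$ has a minimal model by Lemma~\ref{lemmaGeneric}.

Now let $X$ be a minimal model of $Y$ or of $Y_0$, with exceptional divisors $E_1,\dots,E_s$. The vectors $b$ for which $-\sum_ib_iE_i$ is ample form a nonempty open cone in $\R^s$. We claim that it is contained in $Q$. It suffices to show that $b\in M$ whenever this divisor is very ample. Over $k$ this is clear. Over $\Kbar$, global generation gives $\cA_b\neq\cA_{b+e_i}$ for each standard basis vector $e_i$. Then $A_b\neq A_{b+e_i}$ by Theorem~\ref{mainExtension} and Nakayama's lemma. Since $k$ is infinite, some $f\in A_b$ lies in none of the $A_{b+e_i}$, and $v(f)=b$.

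Thus the ample cone of $X$ contains a generic $b$. Then $X$ is a fiber of $\cX_b$, and we are done by Lemma~\ref{lemmaGeneric}.
\end{proof}

\section{Smoothness and cohomology of the lift}

In this section we prove Theorem~\ref{mainResolutions}. Since $\cX$ is not proper over $W$, we will compare the cohomology of its fibers using the following standard contraction lemma. Let $\Lambda=\Z/\ell^a$ with $\ell\neq p$.

\begin{lemma}\label{lemmaContraction}
Let $O$ be a $W$-algebra, let $f\colon\cX\to\cY_O$ be a proper $\bG_m$-equivariant morphism, and let $o\subset\cY_O$ be the vertex section. Then the restriction map $H^*(\cX,\Lambda)\to H^*(f^{-1}(o),\Lambda)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\cF$ be the extension by zero of the restriction of $Rf_*\Lambda$ to $\cY_O\smallsetminus o$. By proper base change, it suffices to show that $\cF$ has no cohomology. The action extends to a map $\sigma\colon\bA^1\times\cY_O\to\cY_O$. By equivariance, $\sigma^*\cF$ is the extension by zero of $\mathrm{pr}_2^*\cF$ from $\bG_m\times\cY_O$. Its cohomology vanishes by homotopy invariance. Since $\sigma$ has the section $\{1\}\times\cY_O$, the cohomology of $\cF$ vanishes too.
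\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainResolutions}]
By Theorem~\ref{mainModels}, $X$ is the special fiber of a projective $\bG_m$-equivariant morphism $f\colon\cX\to\cY$, where $\cX$ is flat over $W$ and $\cX_{\Kbar}$ is a crepant model of $Y_0$. By flatness, $\cX$ is smooth over $W$ along $X$. The image in $\cY$ of the non-smooth locus is closed, is $\bG_m$-stable, and misses the vertex of $Y$. Hence it is empty. So $\cX$ is smooth over $W$, and $\cX_{\Kbar}\to Y_0$ is a crepant resolution.

Let $O$ be the integral closure of $W$ in $\Kbar$. It is a strictly henselian valuation ring with residue field $k$. Smooth morphisms are locally acyclic, so the restriction map
\[
H^*(\cX_O,\Lambda)\to H^*(\cX_{\Kbar},\Lambda)
\]
is an isomorphism. By Lemma~\ref{lemmaContraction}, applied over $O$ and over $k$, the restriction map $H^*(\cX_O,\Lambda)\to H^*(X,\Lambda)$ is identified with the restriction from the proper $O$-scheme $f^{-1}(o)$ to its special fiber. This is an isomorphism by proper base change. Both restriction maps respect cup products, and we conclude by taking the limit over $a$.
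\end{proof}

\section{Examples}

We close with two examples. The first has a non-reduced group scheme, and the second has no projective crepant resolution.

\begin{example}
Let $p=3$, and let $G=\mu_3\rtimes\Z/2$ act on $\bA^3$ as in the last section of \cite{SU}: the subgroup $\mu_3$ has weights $(1,-1,0)$, and the involution sends $(x,y,z)$ to $(y,x,-z)$. The canonical lift is given by the same formulas, and $G_0$ is the symmetric group on three letters. In terms of the invariants $\alpha=x^3+y^3$, $\beta=xy$, $\gamma=z^2$ and $\delta=(x^3-y^3)z$, we have
\[
\cR=W[\alpha,\beta,\gamma,\delta]/\bigl(\delta^2-\gamma(\alpha^2-4\beta^3)\bigr).
\]
The fixed lines of the three involutions of $G_0$ all coincide modulo $3$, so the fixed loci are arranged differently in the two fibers of $\cV$. Nevertheless, Theorem~\ref{mainResolutions} shows that the crepant resolution constructed in \cite{SU} is the reduction of a crepant resolution of $V_0/G_0$. Its Euler number $3$ is the number of conjugacy classes of $G_0$.
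\end{example}

\begin{example}
Let $G$ be the Weyl group of type $E_8$, let $p>7$, and let $V=\mathfrak h\oplus\mathfrak h^*$, where $\mathfrak h$ is the reflection representation. The junior elements of $G_0$ are the $120$ reflections, which form one conjugacy class. So $s=1$ by \cite{ItoReid}. The crepant divisor comes from the transversal $A_1$-singularity along the image of the subspaces fixed by reflections. Hence $A_b$ consists of the invariants that vanish to order at least $2b$ along all $120$ of these subspaces.

By Theorem~\ref{mainExtension}, the dimension of the space of such invariants in each degree is the same as in characteristic $0$. This holds for every $b$, however large $b$ is compared to $p$. By Theorem~\ref{mainModels}, the $16$-dimensional variety $\Proj\bigoplus_bA_b$ is the unique minimal model of $V/G$, and it is the reduction of the minimal model of $V_0/G_0$. Finally, $V_0/G_0$ has no crepant resolution by \cite{GinzburgKaledin}, so Theorem~\ref{mainResolutions} shows that this minimal model is singular for every $p>7$.
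\end{example}

\end{document}
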